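\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\st}{\mathrm{st}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}
\title{Growth rates of the homotopy groups of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first $N$ homotopy groups of a noncontractible $2$-connected finite complex with torsion-free homology have total $p$-rank at least $\exp(c\log^3N)$, at every prime $p$. The same holds at odd primes for all nonabelian compact connected Lie groups. This order of growth is optimal. Both results follow from a criterion for arbitrary simply connected finite complexes.
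\end{abstract}
\maketitle

\section{Introduction and main results}

There is no noncontractible simply connected finite complex whose homotopy groups are all known. One can still ask how large these groups are. Fix a prime $p$ and a simply connected finite complex $X$ with $\widetilde H_*(X;\F_p)\neq0$.

\begin{Definition}
The growth function of $X$ is
\[g_X(N)=\sum_{i\le N}\dim_{\F_p}\big(\pi_i(X)\otimes\F_p\big).\]
\end{Definition}

Two general bounds are available. The first goes back to Serre \cite{Se}, see \cite{MN} for all primes. The second is due to Burklund and Senger \cite[Appendix A]{Bu}.

\begin{Theorem}\label{t:known}
The function $g_X$ is unbounded. Moreover,
\[g_X(N)\le\exp\big(O(\log^3N)\big)\cdot\dim H_{\le N}(\Omega X;\F_p).\]
\end{Theorem}

When $H_*(\Omega X;\F_p)$ grows exponentially, so does $g_X$, by Iriye \cite{Ir}. When it grows polynomially, as it does for Lie groups, the two bounds are far apart. This leads to the problem of finding the correct quantitative form of Serre's theorem. We solve it under the following hypothesis. Homology theories are reduced, and $K(h)$ is Morava $K$-theory at $p$.

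\begin{Definition}\label{d:periodic}
We say that $X$ \emph{has a periodic homology class} if there are $h\ge1$, a finite complex $B$, a map $\Sigma^{j}B\to B$ with $j>0$ that is an isomorphism on $K(h)_*$, and a map $B\to X$ that is nonzero on $K(h)_*$.
\end{Definition}

\begin{Theorem}\label{t:main}
If $X$ has a periodic homology class, then there is $c>0$ such that
\[g_X(N)\ge\exp(c\log^3N)\qquad\text{for all large }N.\]
\end{Theorem}

\begin{Theorem}\label{t:cases}
Theorem \ref{t:main} applies in each of the following cases.
\begin{enumerate}
\item Some map from a triple suspension to $X$ is nonzero on $K(1)_*$.
\item $X$ is $2$-connected and $H_*(X;\Z)$ has no $p$-torsion.
\item $p$ is odd and $X$ is a homotopy associative $H$-space.
\end{enumerate}
If in addition $H_*(\Omega X;\F_p)$ has polynomial growth, as it always does in (c), then $\log g_X(N)\in\Theta(\log^3N)$.
\end{Theorem}

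\begin{Remark}
Passing to universal covers, (c) determines the order of $\log g_G$ at odd primes for every nonabelian compact connected Lie group $G$. This includes $E_8$ at the torsion primes $3$ and $5$. We do not assume that $X$ is built from spheres by fibrations. We do not know whether the hypothesis of Theorem \ref{t:main} can be dropped, see Section \ref{s:questions}.
\end{Remark}

\begin{Remark}
Here is how this relates to earlier work.
\begin{enumerate}
\item Exponential growth of torsion is known for many suspensions \cite{HW}. For complexes whose loop space homology grows polynomially we know of no superpolynomial lower bound in the literature.
\item Burklund \cite{Bu} conjectured the rate $\exp(\Theta(\log^3N))$ for the stable stems. He deduced it from conjectures of Mahowald, Ravenel and Shick \cite{MRS}, which relate certain Thom spectra $y(m)$ to triple loop spaces of spheres. We take that relation from \cite{MRS}, and the idea of dividing the size of a homology group by the number of cells of the coefficient spectrum from \cite{Bu}. We need $\pi_*y(m)$ only in a finite range, where no conjecture is involved.
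\item Lemma \ref{l:linear} says that iterated looping makes Morava $K$-theory stable. It is a quantitative relative of results of Kuhn \cite{Ku} and of Stacey and Whitehouse \cite{SW}. The resolution of spheres in Section \ref{s:spheres} is due to Arone, Mahowald and Dwyer \cite{AM,AD}, and its Morava $E$-theory was described by Behrens and Rezk \cite{BR}.
\end{enumerate}
\end{Remark}

The proof has three steps. The given class at height $h$ produces, at every large height $n$, a class of degree $p^{O(n)}$ in the connective Morava $K$-theory of an iterated loop space of $X$. This class is detected in a finite spectrum of dimension $p^{O(n)}$. We can then multiply it by $\exp(cn^3)$ independent elements of a spectrum that has only $\exp(O(n^2))$ cells in the relevant range.

\section{Iterated loop spaces and consequences}

\begin{Notation}
We localize $X$ and all spheres at $p$, and let $n$ tend to infinity. A quantity is \emph{small} if its absolute value is $p^{O(n)}$. Constants may depend on $p$, on $X$ and on the data in Definition \ref{d:periodic}.

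Write $MU$ for $p$-local complex cobordism, with $MU_*=\Z_{(p)}[x_1,x_2,\dots]$. Take $x_{p^i-1}=v_i$ to be the coefficient of $x^{p^i}$ in the $p$-series $[p](x)$, and set $x_0=p$. Put
\[u=v_h,\qquad v=v_n,\qquad \nu=|v|=2p^n-2.\]
Let $k$ and $C$ be the quotients of $MU$ with homotopy $\F_p[v]$ and $\F_p[u,v]$. They are $E_1$-algebras over $MU$ by \cite{An}. The quotient $C_a=C/u^a$ has a unital multiplication and is an extension of $a$ shifts of $k$.

For a pointed space $Y$ let
\[S_DY=\Sigma^D\Sigma^\infty\Omega^DY,\]
and let $\sigma\colon S_{D+1}Y\to S_DY$ be evaluation. We call $D$ the \emph{depth}. Given a small upper bound $L$ for the depth, put $\tau=v^{2L}\sigma$.
\end{Notation}

Let $X(q)$ be Ravenel's $E_2$-ring, the Thom spectrum over $\Omega SU(q)$, localized at $p$. The map $X(q)\to MU$ is $(2q-1)$-connected. We construct the following coefficient spectrum in Section \ref{s:thom}.

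\begin{Proposition}\label{p:Q}
Let $n$ be large and $b=\lfloor n/12\rfloor$. Let $q=p^m$, where $m>2n$ and $m\equiv\lfloor n/2\rfloor\pmod n$. There is a connective $X(q)$-module $Q$ with the following properties.
\begin{enumerate}
\item $H_*(Q;\F_p)$ embeds in the dual Steenrod algebra, and $p$ and $v$ annihilate $H_*(Q;\Z)$.
\item Let $f_1,\dots,f_w$ be composable maps of connective spectra. Suppose that for each $f_j\colon Y\to Y'$ the map $v\wedge f_j\colon\Sigma^\nu Y\to k\wedge Y'$ is null. Then $v^w(f_w\cdots f_1)_*$ vanishes on $Q_i$ if $i+w\nu<w(q-1)$.
\item Let $s\nu\le q-2$, and let $\theta\colon Z\to k/v^s$ be a map from a finite spectrum of dimension at most $q-2$. There is a map $\theta_Q\colon Z\wedge Q\to Q/v^s$ such that $\theta_Q(z\wedge y)=v^jy$ whenever $y\in\pi_*Q$, $z\in\pi_*Z$ and $\theta(z)=v^j\ne0$.
\item If $0<s\nu\le q-2$, then the image of $v^{s-1}\colon\bigoplus_{i\le2p^{4b}q}\pi_iQ\to\pi_*(Q/v^s)$ has length at least $p^{b^3}$.
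\end{enumerate}
\end{Proposition}

The next two propositions are proved in Section \ref{ss:compare} and Section \ref{s:spheres}, respectively.

\begin{Proposition}\label{p:compare}
There is a small $\lambda$, independent of $L$, $r$, $q$ and $W$ below, such that the following hold for $\lambda\le D\le L$.
\begin{enumerate}
\item Let $r=2^J-1\le p^{n^2}$. There is a map from $S_DX$ to a finite spectrum $Z$ with cells in dimensions between $-rD$ and $r\dim X$, such that $\tau^\lambda$ kills the kernel of $k_i(S_DX)\to k_i(Z)$ whenever $i+2L\lambda\nu<r$.
\item Let $t=p^nq\le p^{n^2}$, and let $W$ be a finite connective spectrum. If $i+2L\lambda\nu<t$, then
\[\operatorname{length}\tau^\lambda\big((Q\wedge W)_i(S_DX)\big)\le 2g_X(t)\cdot\dim H_{\le t}(Q\wedge W;\F_p).\]
\end{enumerate}
\end{Proposition}

\begin{Proposition}\label{p:survive}
Suppose that $X$ has a periodic homology class. For every small $\lambda$ there are small $L\ge D\ge2\lambda$, a small $i$, and $x\in k_i(S_DX)$ with $\tau^{2\lambda}x\ne0$.
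\end{Proposition}

We first show how these statements give the main results.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\lambda$ from Proposition \ref{p:compare}, and then $L,D,i,x$ from Proposition \ref{p:survive}. Choose a small $r=2^J-1$ exceeding the degree of $\tau^{2\lambda}x$. Let $S_{D-\lambda}X\to Z$ be the map of Proposition \ref{p:compare}(a). Then $\tau^\lambda x$ has nonzero image in $k_*(Z)$.

Since $k_*$ is a graded principal ideal domain, $k\wedge Z$ is a wedge of shifts of $k$ and of modules $k/v^j$. Project to a summand in which this image is nonzero, and truncate above its degree. After a small shift of $Z$ we obtain a $k$-module map $\theta\colon k\wedge Z\to k/v^s$, with $s$ small, such that
\[\theta(\sigma^\lambda x)=v^{s-1-2L\lambda}.\]
Let $W$ be the $i$-skeleton of a minimal cell structure on $k$, and lift $x$ to $W_i(S_DX)$. Choose $m=O(n)$ as in Proposition \ref{p:Q} so that $q-2$ exceeds $r$, $s\nu$ and $\dim(W\wedge Z)$. Put $t=p^nq$.

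Apply Proposition \ref{p:Q}(c) to the restriction of $\theta$ to $W\wedge Z$. For $y\in\pi_*Q$ we get
\[\theta_Q\big(\tau^\lambda(x\wedge y)\big)=\theta_Q\big(\sigma^\lambda x\wedge v^{2L\lambda}y\big)=v^{s-1}y .\]
By Proposition \ref{p:Q}(d) and Proposition \ref{p:compare}(b),
\[p^{b^3}\le 2t\,g_X(t)\cdot\dim H_{\le t}(Q\wedge W;\F_p).\]
The homology of $Q$ and of $W$ embeds in the dual Steenrod algebra. That algebra has $O(\log t)$ generators of degree at most $t$, so the last factor is $\exp(O(\log^2t))=\exp(O(n^2))$. Hence $g_X(p^{An})\ge\exp(c'n^3)$ for constants $A,c'>0$ and all large $n$. Since $g_X$ is nondecreasing, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cases}]
(a). Extend $\alpha_1\in\pi_{2p}(S^3)$, which is $\eta$ for $p=2$, over the Moore space $P=S^{2p}\cup_pe^{2p+1}$. The Milnor operation $Q_1$ is nonzero on the cofiber, so $P\to S^3$ is onto on $K(1)_*$. By \cite{CN}, the space $P$ has an Adams self-map, which is a $K(1)_*$-isomorphism. Given $\Sigma^3Y\to X$, we may assume that $Y$ is finite, and we take $B=P\wedge Y$.

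(b). The first nonzero group $\widetilde H_j(X;\Z_{(p)})$ is free and spherical, and $j\ge3$. The Atiyah--Hirzebruch spectral sequence for $K(1)_*X$ collapses because the homology is torsion-free. So some map $S^j\to X$ is nonzero on $K(1)_*$, and (a) applies.

(c). Let $\Phi_1$ be the Bousfield--Kuhn functor at height one, and let $M$ be the module of primitives in $K^1(X;\Z_p)$. Bousfield \cite[Theorems 6.3 and 8.1]{Bo} shows that the map $\Phi_1X\to L_{K(1)}\Sigma^\infty X$ identifies $K^1(\Phi_1X;\Z_p)$ with $M/\psi^pM$. The eigenvalues of $\psi^p$ on $M\ne0$ are positive powers of $p$, so this quotient is nonzero mod $p$. Thus the map is nonzero on $K(1)_*$. It remains so on some finite type one spectrum mapping to $\Phi_1X$. A map from such a spectrum is represented by a map to $X$ from a finite complex with a $v_1$-self-map \cite{Ku}, as required.

The last assertion follows from Theorem \ref{t:known}. In case (c), $H^*(X;\F_p)$ is a finite tensor product of monogenic algebras. The Eilenberg--Moore spectral sequence then gives polynomial growth of $H_*(\Omega X;\F_p)$.
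\end{proof}

\subsection{Preparation for the proof: linearization}

Write $P_r$ for Goodwillie's $r$-excisive approximation \cite{Go}. A functor $E$ is $c$-reduced if $P_{c-1}E=*$. For reduced functors $F,G$, with $F$ preserving filtered colimits, we have $P_r(FG)\simeq P_r(P_rF\circ G)\simeq P_r(F\circ P_rG)$ by \cite[Proposition 3.1]{AC}.

We treat two settings at once.
\begin{itemize}
\item[(I)] $Y$ is a pointed space, $E$ is a connective spectrum, and $\mathcal H(E)=N_*(E)$ in degrees at most $t$. Either $N=C_a$ with $a$ small and $t=p^{n^2}$, or $N=Q\wedge W$ and $t=p^nq\le p^{n^2}$. Note that $C_1=k$.
\item[(II)] $Y$ and $E$ are reduced functors from pointed spaces to pointed spaces and to spectra. Here $\mathcal H(E)=k_*((P_rE)(X))$, with $r\le p^{n^2}$.
\end{itemize}
Put $\mathcal H^D(Y)=\mathcal H(S_DY)$. Up to a shift of degree, $\mathcal H^D(\Omega Y)=\mathcal H^{D+1}(Y)$. There is a stabilization map $\st\colon\mathcal H^D(\Omega^\infty E)\to\mathcal H(E)$. It commutes with $\tau$ if we let $\sigma$ act on the target as the identity.

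A map commuting with $\tau$ is \emph{$\lambda$-injective} if $\tau^\lambda$ kills its kernel, and \emph{$\lambda$-surjective} if $\tau^\lambda$ kills its cokernel. It is \emph{$\lambda$-bijective} if it is both. These assertions concern only elements of depth at most $L$ that stay within the allowed depths and degrees when $\tau^\lambda$ is applied.

\begin{Lemma}\label{l:exact}
If $Y'\to Y\to Y''$ is a fiber sequence, then $\sigma$ carries the kernel of $\mathcal H^{D+1}(Y)\to\mathcal H^{D+1}(Y'')$ into the image of $\mathcal H^D(Y')$.
\end{Lemma}

\begin{proof}
The fiber of $Y'\to Y$ is $\Omega Y''$, so there is a natural map from $\Sigma\Omega Y''$ to the cofiber $Y/Y'$. Its restriction to $\Sigma\Omega Y$ is, up to sign, evaluation followed by the quotient map. Apply this to the $D$-fold looping of the sequence.
\end{proof}

Write $\mathrm{Sym}^jE=(E^{\wedge j})_{h\Sigma_j}$.

\begin{Lemma}\label{l:euler}
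There is a small $\mu$, depending only on $p$, $n$ and $a$, such that $v^\mu$ kills the map induced on $\mathcal H$ by any suspension of
\[\Sigma^\mu\bigvee_{j\ge2}\mathrm{Sym}^jE\longrightarrow\bigvee_{j\ge2}\mathrm{Sym}^j\Sigma^\mu E.\]
\end{Lemma}

\begin{proof}
By the transfer we may replace $\Sigma_j$ with a Sylow $p$-subgroup $P$. Let $\bar\rho_{\mathbb C}$ be its reduced complex permutation representation. It contains a character of order dividing $p$. Indeed, it contains the trivial character if $P$ is intransitive. Otherwise a point stabilizer lies in a normal subgroup of index $p$.

Over $\F_p[u,v]$ the series $[p](x)$ is congruent to a unit times $vx^{p^n}$ modulo $u$. Hence $v^ax^{ap^n}=0$ in $C_a^*(B\Z/p)$. So $v^a$ times the Euler class $S^0\to C_a\wedge S^{ap^n\bar\rho_{\mathbb C}}$ is null as a map of spectra with $P$-action. Smash with $E^{\wedge j}$ and take homotopy orbits. If $f$ is the displayed map for $\mu=2ap^n$, we find that $v^a\wedge f$, with coefficients in $C_a$, is naturally null.

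This settles $N=C_a$ and setting (II). For $N=Q\wedge W$, use the case $a=1$ and Proposition \ref{p:Q}(b) with $w=2p^n$.
\end{proof}

\begin{Lemma}\label{l:linear}
The map $\st$ is $\lambda$-bijective for all $E$, with $\lambda=O(n^4\mu)$.
\end{Lemma}

\begin{proof}
First let $E=\Sigma^{D+1}\Sigma^\infty Y$, and consider depths $D'\le D$. The Snaith splitting gives
\[S_{D'}\Omega^\infty E\simeq\Sigma^{D'}\bigvee_{j\ge1}\mathrm{Sym}^j\Sigma^{-D'}E.\]
It is natural in the connected space $\Sigma^{D+1-D'}Y$, so it identifies $\sigma^\mu$ on the summands $j\ge2$ with the map of Lemma \ref{l:euler}. The map $\st$ is the projection to $j=1$. It is therefore surjective and $\mu$-injective.

Next consider depths at most $D$, and assume in setting (I) that $E$ is $(D+2)$-connective. Form the cofiber sequence
\[E_0=S_{D+1}\Omega^\infty E\longrightarrow E\longrightarrow E'.\]
The first paragraph applies to $E_0$ and $\Sigma E_0$. Let $\lambda_s(E)$ and $\lambda_i(E)$ be the least exponents for which $\st$ is surjective and injective in our sense. We claim that
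\begin{align*}
\lambda_s(E)&\le\lambda_s(E')+\mu+1,\\
\lambda_i(E)&\le\lambda_i(E')+\lambda_s(\Sigma^{-1}E')+\mu+1.
\end{align*}
In the following two chases, each step is taken after applying the corresponding power of $\tau$.

Let $y\in\mathcal H(E)$. Lift its image in $\mathcal H(E')$ to a class on $\Omega^\infty E'$. The image of that class on $\Omega^\infty\Sigma E_0$ has zero stabilization, so it dies. By Lemma \ref{l:exact}, the class comes from some $x$ on $\Omega^\infty E$. Then $y-\st(x)$ comes from $\mathcal H(E_0)$, and so it lifts.

Let $x$ be a class on $\Omega^\infty E$ with $\st(x)=0$. Its image on $\Omega^\infty E'$ dies, so $x$ comes from some $x_0$ on $\Omega^\infty E_0$. Now $\st(x_0)$ comes from $\mathcal H(\Sigma^{-1}E')$. Subtracting a class from $\Omega^\infty\Sigma^{-1}E'$, we may assume that $\st(x_0)=0$. Then $x_0$ dies. This proves the claim.

In (I), if $E$ is $(D+1+c)$-connective, then $\Sigma^{-1}E'$ is $(D+1+2c)$-connective by the Freudenthal theorem. In (II), if $E$ is $c$-reduced, then $E'$ is $2c$-reduced, because the fiber of $\Sigma^\infty\Omega^\infty\to\mathrm{Id}$ is $2$-reduced. Source and target of $\st$ vanish once $c>t$ in (I), and once $c>r$ in (II). The recursion thus ends after $O(n^2)$ steps and gives the stated bound.

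It remains to treat a general connective $E$ in (I). The Hurewicz image of $v$ is divisible by $p$, so $v$ kills $H_*(N;\Z)$. Hence $v^2$ kills the $N$-homology of every Eilenberg--Mac Lane spectrum. It follows that $v^{2D}$ kills the kernel and cokernel of $N_*(E_{\ge D})\to N_*(E)$, where $E_{\ge D}$ is the $D$-connective cover. Moreover, $S_D\Omega^\infty E=S_D\Omega^\infty E_{\ge D}$. Apply the previous case to $E_{\ge D}$ in depths at most $D-2$.
\end{proof}

We will use the following form of the five lemma.

\begin{Lemma}\label{l:five}
Let $f$ be a natural map between two systems that satisfy Lemma \ref{l:exact}. Let $Y_{j+1}\to Y_j\to\Omega^\infty E_j$ be fiber sequences for $0\le j<J$. Suppose that $f$ is $\lambda$-bijective on $Y_J$, on all $\Omega^\infty E_j$, and on their loop spaces, with $\lambda\ge1$. Then $f$ is $O(J\lambda)$-injective on $Y_0$ and $O(J^2\lambda)$-surjective on $\Omega Y_0$.
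\end{Lemma}

\begin{proof}
Apply the usual chase to
\[\Omega Y_{j+1}\to\Omega Y_j\to\Omega^{\infty+1}E_j\to Y_{j+1}\to Y_j\to\Omega^\infty E_j.\]
Each use of exactness costs one factor $\tau$. The injectivity exponent of $Y_j$ exceeds that of $Y_{j+1}$ by $O(\lambda)$. The surjectivity exponent of $\Omega Y_j$ is at most that of $\Omega Y_{j+1}$, plus the injectivity exponent of $Y_{j+1}$, plus $O(\lambda)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:compare}}\label{ss:compare}

(a). Take $Z=(P_rS_D)(X)$. By \cite{Ar}, the $j$th layer of this functor at $X$ is
\[\Sigma^D\,\mathrm{Conf}_j(\mathbb R^D)_+\wedge_{\Sigma_j}(\Sigma^{-D}\Sigma^\infty X)^{\wedge j}.\]
The unordered configuration space is equivalent to a finite complex of dimension $(D-1)(j-1)$. So $Z$ is finite, with cells in the stated range.

Let $Y_j$ be the fiber of $P_r\mathrm{Id}\to P_{2^j-1}\mathrm{Id}$. Then $Y_0=P_r\mathrm{Id}$ and $Y_J=*$. The fiber of $P_{2^{j+1}-1}\mathrm{Id}\to P_{2^j-1}\mathrm{Id}$ is $2^j$-reduced and $(2^{j+1}-1)$-excisive. By \cite{ADL} it has the form $\Omega^\infty E_j$, where $E_j$ is a $(2^{j+1}-1)$-excisive functor to spectra with the same layers. Each $E_j(X)$ is $2$-connective, and there are fiber sequences $Y_{j+1}\to Y_j\to\Omega^\infty E_j$.

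Consider the natural map
\[f\colon k_*\big(S_D(Y(X))\big)\longrightarrow k_*\big((P_r(S_DY))(X)\big).\]
For $Y=\Omega^\infty E_j$ both sides stabilize to $k_*(E_j(X))$, since $E_j$ is $r$-excisive. Apply Lemma \ref{l:linear} in setting (I) to the source and in setting (II) to the target. It shows that $f$ is bijective up to a small power of $\tau$. The same holds for the loop space of $Y$. By Lemma \ref{l:five}, $f$ is $\lambda$-injective on $P_r\mathrm{Id}$ for a small $\lambda$.

For $Y=P_r\mathrm{Id}$ the target is $k_*Z$. The map $X\to(P_r\mathrm{Id})(X)$ is $r$-connected, so the source is $k_*(S_DX)$ in degrees below $r$.

(b). Let $Y_j$ be the $(2^j+1)$-connective cover of $X$. There are fiber sequences $Y_{j+1}\to Y_j\to\Omega^\infty E_j$, where $E_j$ has the homotopy groups of $X$ in degrees $2^j+1,\dots,2^{j+1}$ and no others. Take $N=Q\wedge W$.

By Lemmas \ref{l:linear} and \ref{l:exact}, a small power of $\tau$ carries the kernel of $\mathcal H^D(Y_j)\to\mathcal H(E_j)$ into the image of the classes on $Y_{j+1}$. These vanish in degrees at most $t$ once $2^j\ge t$. For a suitable small $\lambda$, the length in question is therefore at most
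\[\sum_j\max_{i'\le t}\operatorname{length}N_{i'}(E_j).\]
Since $p$ kills $H_*(N;\Z)$, for finitely generated $A$ each group $H_i(N;A)$ with $i\le t$ has length at most $2\dim(A/p)\dim H_{\le t}(N;\F_p)$. The Postnikov filtration of the $E_j$ now gives the bound. \qed

\section{Spheres and consequences}\label{s:spheres}

Let $\Phi$ be the Bousfield--Kuhn functor at height $n$ \cite{Ku}. It preserves fiber sequences, and $\Phi\Omega^\infty E=L_{T(n)}E$. Put $A=v^{-1}C_a$. This is an extension of shifts of $K(n)$, so $A_*\Phi\Omega^\infty E=A_*E$.

Each reduced functor $F$ has assembly maps $F(Y)\wedge Y'\to F(Y\wedge Y')$. We write $\mathrm{susp}$ for the resulting maps $\Sigma^{l-e}F(S^e)\to F(S^l)$. Set
\[e=3+4(n+1)p^h.\]

\begin{Proposition}\label{p:sphere}
Let $l\ge e$ be small and odd, and let $0\ne\varphi\in\F_p[u,v]$ be homogeneous of small degree. There are small $a,D_0,\lambda'$ with the following property. For every small $L\ge D_0+\lambda'$ there is a class $z\in(C_a)_*(S_{L-\lambda'}S^e)$ of small degree such that the image of $\varphi\cdot\mathrm{susp}(z)$ in $(C_a)_*(S_{D_0}S^l)$ is killed by no power of $v$.
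\end{Proposition}

\begin{proof}[Proof of Proposition \ref{p:survive}]
Iterating the self-map of $B$ gives a map $\alpha\colon S^e\wedge B'\to X$ that is nonzero on $K(h)_*$. Here $B'$ is one of finitely many suspensions of $B$.

For large $n$, the dimensions of $B'$ and $X$ are less than $\nu$. The generators and relations of their $k(h)$-homology then lift along $C\to C/v=k(h)$. So $C\wedge B'$ and $C\wedge X$ are wedges of shifts of $C$ and of modules $C/u^j$. Only the free summands survive when we reduce mod $v$ and invert $u$. Omitting shifts, which are $O(n)$, we therefore find $C$-module maps
\[C\longrightarrow C\wedge B'\xrightarrow{\ \alpha\ }C\wedge X\longrightarrow C\]
whose composite is multiplication by some $\varphi\ne0$ of degree $O(n)$.

Choose a Spanier--Whitehead duality $X\wedge X^\vee\to S^l$. We take $l=O(n)$ odd and so large that the composite $S^e\wedge B'\wedge X^\vee\to S^l$ is an $e$-fold suspension. This is possible by the Freudenthal theorem. Assembly and duality give maps
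\[S_D(S^e)\wedge B'\longrightarrow S_DX\longrightarrow S_D(S^l)\wedge\Sigma^{-l}X.\]
They commute with $\sigma$, and their composite is $\mathrm{susp}\wedge\alpha$. Combine them with the $C$-module maps above. We see that on $C_a$-homology the map $\varphi\cdot\mathrm{susp}$ factors through $(C_a)_*(S_DX)$, compatibly with $\sigma$ and $v$.

Apply Proposition \ref{p:sphere} with $L=D_0+\lambda'+2a\lambda$. The image of $z$ in $(C_a)_*(S_{L-\lambda'}X)$ has small degree and is not killed by $\tau^{2a\lambda}$. Let $i_0$ be the degree of its image under $\tau^{2a\lambda}$. Suppose that $\tau^{2\lambda}$ vanished on $k_i(S_DX)$ for all $2\lambda\le D\le L$ and $i\le i_0$. Then each application of $\tau^{2\lambda}$ would move our class one step down the $u$-adic filtration of $C_a$. That filtration has length $a$, which is a contradiction.
\end{proof}

\subsection{Preparation for the proof: the layers}

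Let $l\ge3$ be odd. We recall the following from \cite{AM,AD}. The Goodwillie layers of the identity at $S^l$ vanish outside the degrees $p^j$. The layer $\DD_j(S^l)$ of degree $p^j$ is $p^j$-connective. Let $V_j=(\Z/p)^j$, with reduced real regular representation $\bar\rho$. Then
\[\Sigma^{-l}\DD_j(S^l)\simeq\Sigma^{-j}\,\mathrm{St}_j\cdot BV_j^{\,l\bar\rho},\]
where $\mathrm{St}_j$ is the Steinberg idempotent of $GL(V_j)$. The map $\mathrm{susp}$ is induced by the inclusion of representations. The cohomology of $\DD_j(S^l)$ is free over $\Lambda(Q_n)$ for $j\ge n+2$. Finally, $\Phi S^l\simeq\Phi\big((P_{p^j}\mathrm{Id})(S^l)\big)$ for $j\ge n$.

Let $\varepsilon\in MU^*(BV_j)$ be the Euler class of $\bar\rho\otimes\mathbb C$. It is the product of the Euler classes of the nontrivial characters. Under the Thom isomorphism, the double suspension is multiplication by $\varepsilon$.

\begin{Lemma}\label{l:layer}
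If $l$ and $a$ are small, then a small power of $v$, independent of $j$, kills the kernel and cokernel of $(C_a)_*\DD_j(S^l)\to A_*\DD_j(S^l)$ in nonnegative degrees.
\end{Lemma}

\begin{proof}
Let $y_1,\dots,y_j$ be a basis of $H^1(V_j;\F_p)$. On the cohomology of the Thom spectrum we have
\[Q_n(y_if)+y_iQ_n(f)=(\beta y_i)^{p^n}f.\]
So the elements $(\beta y_i)^{p^n}$ form a regular sequence of null-homotopic endomorphisms of this $Q_n$-complex. Its homology therefore embeds in the homology of the quotient by them, and lies in degrees at most $lp^j+2jp^n$. For $j\ge n+2$ the $Q_n$-homology of $\DD_j(S^l)$ vanishes. Hence, for all $j$, it lies in degrees below one small bound.

Write $k\wedge\DD_j(S^l)$ as a wedge of shifts of $k$ and of modules $k/v^i$. The cells of each summand other than $k/v$ contribute to the $Q_n$-homology. So the torsion has small exponent, and the free generators have small degree. This proves the assertion for $k$, in all degrees above any small negative bound. The case of $C_a$ follows from its filtration.
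\end{proof}

\begin{Lemma}\label{l:susp}
For $l$ and $\varphi$ as in Proposition \ref{p:sphere}, there is a small $a$ such that $\varphi\cdot\mathrm{susp}\colon A_*\Phi S^e\to A_*\Phi S^l$ is nonzero.
\end{Lemma}

\begin{proof}
Let $\mathcal O=\F_p[v^{\pm1}][[u]]$, completed in the graded sense, and let $\mathcal F=\mathcal O[u^{-1}]$. For odd $i\ge3$ put
\[M(i)=\operatorname{holim}_a\ v^{-1}C_a\wedge\Sigma^{-i}\Phi S^i.\]
This spectrum has $n+1$ layers, and their homotopy is finitely generated over $\mathcal O$. Let $U=\operatorname{colim}_i\pi_*M(i)[u^{-1}]$, and let $U_i\subset U$ be the image of $\pi_*M(i)$. Each $U_i$ is a finite free $\mathcal O$-module.

\emph{We first show that $U\ne0$.} The colimit on the $j$th layer can be computed along even multiples of $\bar\rho$. Up to a shift by $j$, it is dual to the Steinberg summand of
\[\big(\mathcal O[[z_1,\dots,z_j]]/([p](z_1),\dots,[p](z_j))\big)[u^{-1},\varepsilon^{-1}].\]
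Over $\mathcal F$, the $p$-torsion of the formal group has a connected part of order $p^h$ and an \'etale quotient of order $p^{n-h}$. The displayed algebra classifies the homomorphisms from $V_j^*$ to the $p$-torsion that inject into the \'etale quotient. Its dimension is $p^{hj}\prod_{i<j}(p^{n-h}-p^i)$.

The group $GL(V_j)$ acts freely on its spectrum, so the algebra is a free $\mathcal F[GL(V_j)]$-module. The Steinberg idempotent has rank $p^{j(j-1)/2}$ on the regular module. By the Gaussian binomial theorem, the Euler characteristic of $U$ is
\[\sum_j(-1)^jp^{hj+j(j-1)/2}\genfrac{[}{]}{0pt}{}{n-h}{j}_p=\prod_{i=h}^{n-1}(1-p^i)\ne0.\]

\emph{We next compare the lattices $U_i$.} The Euler class $x$ of a character satisfies $x^{p^h}(u+x(\cdots))=0$. Multiplying these relations gives, for $1\le j\le n$,
\[\varepsilon^{p^h}u^{p^n}=\varepsilon^{p^h+1}\varepsilon'\]
for some class $\varepsilon'$. Write $i=3+2c$. Then $\varepsilon^{p^h}u^{cp^n}$ is a multiple of $\varepsilon^c$, so it kills the kernel and cokernel of $\varepsilon^c$ on the homology of each Thom spectrum.

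Let $T(i')$ be the cofiber of $M(i')\to M(i'+2c)$. Its zeroth layer is zero, and its other layers are summands of cones of $\varepsilon^c$. By the previous paragraph, $u^{2cp^n}$ times the map $T(i')\to T(i'+4p^h)$ is zero on the homotopy of each layer. Hence $u^\gamma$ times the map $T(3)\to T(e)$ is zero on homotopy, where $\gamma=2(n+1)cp^n$. It follows that
\[u^\gamma U_i\subset U_e.\]

Since the $U_i$ span $U$, we get $U_e\ne0$. Now take $i=l$, so that $\gamma$ is small. Some $z\in\pi_*M(e)$ has image outside $u^{\gamma+1}U_l$. Thus $\varphi\cdot\mathrm{susp}(z)\notin u^a\pi_*M(l)$ for $a=\gamma+|\varphi|+1$. Finally, $\pi_*M(l)/u^a$ embeds in $A_*(\Sigma^{-l}\Phi S^l)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sphere}}

Take $a$ from Lemma \ref{l:susp}, and put $D_0=3+2nap^n$. We have $\varepsilon^{ap^n}=0$ in $A^*(BV_j)$ for $j\ge1$. So after smashing with $A$, the map $\mathrm{susp}$ from $S^3$ to $S^{D_0}$ is null on the part of the tower formed by the layers $1,\dots,n$. It is an equivalence on the zeroth layer. The boundary map out of the zeroth layer for $S^{D_0}$ is therefore null. In other words,
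\[A\wedge\Phi S^{D_0}\longrightarrow A\wedge S^{D_0}\]
has an $MU$-linear section.

Combine this section with the assembly map $\Phi(S^{D_0})\wedge\Omega^{D_0}Y\to\Phi Y$. For $D\ge D_0$ we obtain natural maps
\[\vartheta\colon(C_a)_*(S_DY)\longrightarrow A_*\Phi Y.\]
They commute with $\sigma$, with $v$ and with assembly. For $Y=\Omega^\infty E$ the assembly map factors through $\Phi(\Omega^\infty\Sigma^\infty S^{D_0})\wedge\Omega^{D_0}Y$. So in that case $\vartheta$ is $\st$ followed by inversion of $v$.

Let $Y_0=S^e$, and let $Y_{j+1}$ be the fiber of $S^e\to(P_{p^j}\mathrm{Id})(S^e)$. There are fiber sequences $Y_{j+1}\to Y_j\to\Omega^\infty\DD_j(S^e)$. By Lemmas \ref{l:linear} and \ref{l:layer}, $\vartheta$ is bijective up to a small power of $\tau$ on each base and on its loop space. For $J=n^2+1$ we have $\Phi Y_J=0$, and $\Omega Y_J$ is $p^{n^2}$-connected. Lemma \ref{l:five} now shows that $\vartheta$ is $\lambda'$-surjective for $S^e$ in small positive degrees. Here $\lambda'$ is small and independent of $L$.

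Choose $z_0\in A_*\Phi S^e$ with $\varphi\cdot\mathrm{susp}(z_0)\ne0$. By periodicity we may take its degree between $1$ and $\nu$. Then $v^{2L\lambda'}z_0=\vartheta(z)$ for a class $z$ of depth $L-\lambda'$ and small degree. The element $\vartheta(\varphi\cdot\mathrm{susp}(z))$ is nonzero, and $v$ acts invertibly on the target of $\vartheta$. \qed

\section{The coefficient spectrum}\label{s:thom}

We now prove Proposition \ref{p:Q}. Recall that $q=p^m$, and put $d=2q-2$.

\subsection{The homotopy of $y(m)$ in a range}

By the theorem of Mahowald and Hopkins, $H\F_p$ is the Thom spectrum of a double loop map on $\Omega^2S^3$. Restrict this map to the fiber of the looped James--Hopf map $\Omega^2S^3\to\Omega^2S^{2q+1}$. The resulting Thom spectrum is an $E_1$-ring $y=y(m)$, see \cite{MRS}. Its mod $p$ homology has the Poincar\'e series of
\begin{equation}\label{e:series}
\F_p[\xi_1,\dots,\xi_m]\otimes\Lambda(\tau_0,\dots,\tau_{m-1}),\qquad|\xi_i|=2p^i-2,\quad|\tau_i|=2p^i-1.
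\end{equation}
The group $G=\Omega^3S^{d+3}$ acts on $y$, with homotopy orbits $H\F_p$. The ring $\Gamma=\Sigma^\infty_+G$ is the free $E_3$-algebra on $S^d$. It is therefore graded by weight. For $w\ge1$, its weight $w$ part $\Gamma_w$ has cells in dimensions $wd,\dots,wd+2w-2$.

\begin{Lemma}\label{l:y}
If $0\le w\le q-2$ and $wd\le i<(w+1)d$, then $\pi_iy\cong H_i(\Gamma_w;\F_p)$.
\end{Lemma}

\begin{proof}
Filter $\Gamma$ by weight and $y$ by the covers $y_{\ge wd}$. Since $\Gamma_w$ is $wd$-connective, this makes $y$ a filtered $\Gamma$-module. Let $M$ be the associated graded module. As $G$ is $(d-1)$-connected, we have $M_0=H\F_p$. We show by induction on the weight that $\Gamma\wedge M_0\to M$ is an equivalence in the stated range.

Assume this in weights below $w$, where $w\ge1$, and let $T$ be the cofiber in weight $w$. Consider the filtered spectrum $Z^\bullet=S^0\otimes_\Gamma y_{\ge\bullet d}$. We have $Z^0=H\F_p$, and $Z^j$ is $jd$-connective. Its graded pieces in weights $0,\dots,w$ are $H\F_p,0,\dots,0,T$. The map from $Z^0$ to the first of these is an equivalence. Thus $Z^w=0$, and $T=\Sigma Z^{w+1}$ is $((w+1)d+1)$-connective.

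On the other hand, $T$ is the cofiber of $\Gamma_w\wedge H\F_p\to M_w$. Its homotopy lies in degrees below $(w+1)d$. So $T=0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:Q}}

Put $R=X(q)$, and write $\otimes$ for the tensor product over $R$. We may view $x_0,\dots,x_{q-2}$ as elements of $\pi_*R$. Omitting the factor $R/v$ in both products, define
\[K=\bigotimes_{2i\le q-2}R/x_i,\qquad Q=\bigotimes_{i\le q-2}R/x_i,\]
with the factors in increasing order of $i$. The natural map $K\to k$ has $(q-1)$-connective fiber $F$.

\emph{Parts (b) and (c).} Let $x,x'\in\pi_*R$ be two of the elements defining $K$. An $R$-module map $\Sigma^{|x|}R/x'\to R/x'$ is determined by its base change to $MU$, because the source has cells of dimension at most $2q-3$. Hence left and right multiplication by $x$ agree on $R/x'$. Moreover, $x$ is null on $R/x$, because $MU/x$ has even homotopy.

Moving $x$ across the factors, we see that it is null on $K$. So $K\to R/x\otimes K$ is split injective, and by iteration so is $K\to K\otimes K$. This gives an $R$-linear unital pairing $K\otimes Q\to Q$.

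In (b), each map $v\wedge f_j$, taken with coefficients in $K$, lifts to $F\wedge Y'$. By the pairing, $v^w(f_w\cdots f_1)_*$ then factors through the homology theory $Q\wedge F^{\wedge w}$. This spectrum is $w(q-1)$-connective, which proves (b). In (c), the map $\theta$ lifts to $R/v^s\otimes K$ for dimension reasons. Composing the lift with the pairing gives $\theta_Q$.

\emph{Part (a).} We claim that $Q/v\simeq y$. We have $H_*(R;\F_p)=\F_p[b_1,\dots,b_{q-1}]$. Each $x_i$ for which $i+1$ is not a power of $p$ maps to a polynomial generator, and the remaining $x_i$ map to zero. Comparison with $MU\otimes Q/v=MU/(x_0,\dots,x_{q-2})$ shows that $H_*(Q/v;\F_p)$ has the Poincar\'e series of \eqref{e:series}.

Consider the map to the dual Steenrod algebra induced by the bottom cohomology class. The homology of $R$ supplies polynomial generators of degrees $|\xi_1|,\dots,|\xi_m|$. Since $Q_j$ detects $v_j$, the homology of $R/v_j$ supplies an indecomposable of degree $|\tau_j|$. Products of these classes span a subspace with the Poincar\'e series of \eqref{e:series}. So the map is injective, and $H_*(Q/v;\F_p)$ is spanned by external products of classes of degree at most $d$.

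The map $y\to H\F_p$ is $d$-connected and multiplicative. Hence $y_*(Q/v)\to H_*(Q/v;\F_p)$ is onto, and $y\wedge Q/v$ is a free $y$-module. Projection to its bottom summand gives a map $Q/v\to y$ that is nonzero on $H_0$. This map is injective on homology. It is then an equivalence, since the Poincar\'e series agree. This proves the claim.

The factor $R/p$ shows that $p$ kills $H_*(Q;\Z)$. So does $v$, whose Hurewicz image is divisible by $p$. Likewise $v$ kills $H_*(Q;\F_p)$, which therefore embeds in $H_*(Q/v;\F_p)$. This proves (a).

\emph{Part (d).} Put $w_0=p^{5b}$ and $\delta=2p^{\lfloor n/2\rfloor}-2$. By the choice of $m$ we have $d\equiv\delta\pmod\nu$. For large $n$,
\[2w_0+1<\delta\qquad\text{and}\qquad w_0(\delta+2)+1<\nu.\]
We show that $v$ is injective on $\pi_iQ$ when $i+\nu+1\le w_0d$. Otherwise both $\pi_{i+\nu+1}y$ and $\pi_iQ$ are nonzero. The latter forces $\pi_{i-j\nu}y\ne0$ for some $j\ge0$. Lemma \ref{l:y} then gives
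\[(w-w')d+\epsilon=(j+1)\nu,\qquad 0\le w,w'\le w_0,\quad|\epsilon|\le2w_0+1.\]
So $(w-w')\delta+\epsilon$ is divisible by $\nu$, and it is zero by the second inequality. The first inequality gives $w=w'$ and $\epsilon=0$. This contradicts $(j+1)\nu>0$.

In this range $\pi_*Q\to\pi_*y$ is therefore onto, and multiplication by $v^{s-1}$ embeds $\pi_*y$ in $\pi_*(Q/v^s)$. For large $n$ this applies to all source degrees up to $2p^{4b}q$.

By \cite{CLM}, $H_*(G;\F_p)$ contains a polynomial algebra on classes of weight $p^{i+j}$, one for each pair $i,j\ge1$. Take the generators with $i,j\le b$, and the monomials in them with all exponents less than $p^b$. There are $p^{b^3}$ such monomials. Each has weight at most $b^2p^{3b}\le p^{4b}$, and hence degree at most $2p^{4b}q$. Lemma \ref{l:y} now gives (d). \qed

\section{Questions}\label{s:questions}

The hypothesis of Theorem \ref{t:main} enters only through Proposition \ref{p:survive}.

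\begin{Question}
Does the bound $g_X(N)\ge\exp(c\log^3N)$ hold for every simply connected finite complex with nonzero mod $p$ homology? Does every such complex that is $2$-connected have a periodic homology class?
\end{Question}

Our constant $c$ is effective, but we have made no attempt to optimize it.

\begin{Question}
If $H_*(\Omega X;\F_p)$ has polynomial growth, does $\log g_X(N)/\log^3N$ converge? Is the limit independent of $X$?
\end{Question}

\end{document}
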